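\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\kk{\mathbf{k}}
\def\ii{\mathrm{i}}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}}


\begin{document}

\title{Hecke algebras and residual finiteness of Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Artin group embeds in its Iwahori--Hecke algebra, and hence in Marin's extension of this algebra, under a condition on triples of generators. The condition holds in extra-large type, and it holds in any dimension if no label is equal to $3$, $4$ or $5$. We also prove that Hecke algebras of Coxeter groups are residually finite rings. It follows that these Artin groups are residually finite, and that their pure subgroups are residually torsion-free nilpotent.
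\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $m_{st}\in\{2,3,\dots,\infty\}$ be its labels. We write $B$ for the corresponding Artin group, $\sigma_s$ for its generators, and $P$ for the kernel of $B\to W$. The Iwahori--Hecke algebra $H=H(W)$ is the quotient of $\Z[h]B$ by the relations $\sigma_s^2=1+h\sigma_s$. It is free over $\Z[h]$ with standard basis $(T_w)_{w\in W}$, and $H/hH=\Z W$. The image of $g\in B$ in $H$ is denoted $T(g)$.

Marin attached in \cite{YH1} to every Coxeter system an extension $\mathcal{C}_W$ of $H$, which generalizes the algebra of braids and ties and again receives $B$. For finite $W$ he determined in \cite{YH2} the structure of $\mathcal{C}_W$ and of the other lattice extensions of $H$. A basic question about these algebras is how much of $B$ they remember. The map $g\mapsto T(g)$ is known to be injective in rank two \cite{LX}. For the classical braid groups its injectivity is a long-standing problem (see \cite{BIG}). In this paper we prove injectivity for a large class of infinite Coxeter groups, and we use it to produce finite quotients of $B$.

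We call \emph{triangle} a set of three generators whose three labels are finite, and we consider the following condition.
\begin{itemize}
\item[$(*)$] The labels $a\leq b\leq c$ of each triangle satisfy
$$
b=2,\quad\text{or}\quad a\geq 4,\quad\text{or}\quad b\geq 6,\quad\text{or}\quad (b\geq 4\text{ and }c\geq 8).
$$
\end{itemize}

\begin{theorem}\label{theo:inj}
Assume $(*)$. If $g\in B$ and $g\neq 1$, then $T(g)$ is not a scalar. In particular $B$ embeds in the group of units of $H$.
\end{theorem}

Our second result does not involve $(*)$. Recall that a group $G$ is \emph{good} \cite[I.2.6]{SERRE} if, for all finite $G$-modules, the cohomology of its profinite completion maps isomorphically to that of $G$.

\begin{theorem}\label{theo:ring}
If $W$ is good, then every nonzero element of $H$ acts nontrivially on some $H$-module of finite cardinality.
\end{theorem}

All finitely generated Coxeter groups are good, by Hughes, M\"oller and Varghese \cite{HMV}. Under $(*)$ this also follows from older results, as we recall in section \ref{sect:groups}. The two theorems together give our main result.

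\begin{theorem}\label{theo:main}
Assume $(*)$. Then $B$ is residually finite, and $P$ is residually torsion-free nilpotent.
\end{theorem}

\begin{corollary}\label{cor:main}
The conclusions of theorems \ref{theo:inj} and \ref{theo:main} hold in each of the following cases:
\begin{enumerate}
\item $B$ is of extra-large type, that is, no label is equal to $2$ or $3$;
\item no label is equal to $3$, $4$ or $5$;
\item there is no triangle.
\end{enumerate}
\end{corollary}

Whether all Artin groups are residually finite is an old question. Those of spherical type are, because they are linear \cite{CW,DIGNE}. So are the even Artin groups of FC type \cite{BMP}, and those whose graph of finite labels is a forest \cite{BJP}. Jankiewicz \cite{JAN} treated a family of two-dimensional Artin groups, including those of rank $3$ with labels at least $4$ other than $(2n+1,4,4)$. Goldman \cite{GOLD} treated the triangle-free graphs which have no square with all labels $2$. To our knowledge, residual finiteness was not known in general in any of the three cases of the corollary. Residual torsion-free nilpotence of $P$ was proved in spherical type by Marin \cite{NILP}. Our deduction of this property from a faithful deformation follows his.

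The proof of theorem \ref{theo:inj} shows that the support of $T(g)$ reaches as far in the Davis complex of $W$ as $g$ does in the Deligne complex of $B$. These complexes and their metrics come from Moussong (see \cite{DAVIS}) and Charney--Davis \cite{CD}, and their local product structure was exploited by Charney \cite{CHARNEY}. We enlarge the dihedral angles, in the spirit of the small cancellation arguments of Appel and Schupp \cite{AS}.

What remains is to exclude cancellations in rank two. For this we use positivity in a fusion ring. The version of the Burau representation over this ring comes from work of Heng and Licata \cite{HL}, and the positivity is akin to that of continued fractions (compare \cite{MO}). The proof of theorem \ref{theo:ring} is a module version of Serre's argument on finite extensions of good groups \cite[I.2.6]{SERRE}.

\section{Rank two}

\subsection{Short products}

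In this section and the next one we extend the scalars of $H$ to $\kk=\Q(h)$. The \emph{support} of an element of $H$ is the set of all $w$ such that $T_w$ occurs in it. The coefficients of $T(g)$ lie in $\Z[h]$, since $T_s^{-1}=T_s-h$. Standard parabolic subgroups and subalgebras are denoted $W_I$, $B_I$, $H_I$, or $W_s$, $B_s$, $H_s$ if $I=\{s\}$. We put $h=v-v^{-1}$, so that the eigenvalues of $T_s$ are $v_+=v$ and $v_-=-v^{-1}$.

Two elementary facts will be used several times. First, $H_s=\kk[T_s]$ is a \emph{field}, because $X^2-hX-1$ is irreducible over $\kk$. Second, the coefficient of $T_s$ in $T_s^n$ is $(v_+^n-v_-^n)/(v_+-v_-)$, which is nonzero for $n\neq0$. Therefore
\begin{equation}\label{eq:top}
\text{if $r_1\cdots r_k$ is reduced and all $n_j\neq 0$, then $r_1\cdots r_k$ is in the support of $T_{r_1}^{n_1}\cdots T_{r_k}^{n_k}$.}
\end{equation}

For the rest of this section $S=\{s,t\}$ and $3\leq m=m_{st}<\infty$. We let $\Delta=\sigma_s\sigma_t\cdots$, with $m$ factors. For an alternating word $u=r_1\cdots r_k$ with $k<m$ we put
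$$
B_u=B_{r_1}\cdots B_{r_k},\qquad H_u=H_{r_1}\cdots H_{r_k}.
$$
Thus $H_u$ is spanned by the $T_w$ with $w\leq u$ in the Bruhat order. We define
$$
\mu(2)=\mu(3)=2,\qquad \mu(4)=3,\qquad \mu(m)=m-2\ \ (m\geq5),\qquad \mu(\infty)=\infty .
$$

\begin{proposition}\label{prop:rank2}
Let $u$ be an alternating word of length $\mu(m)$, and $g\in B$. If $T(g)\in H_u$, then $g\in B_u$.
\end{proposition}

We first dispose of the powers of the central element $\Delta^2$.

\begin{lemma}\label{lem:center}
Let $u$ have length less than $m$, and let $g=\Delta^{2n}g'$ with $g'\in B_u$. If $T(g)\in H_u$, then $n=0$.
\end{lemma}
\begin{proof}
Over an algebraic closure of $\kk$ the algebra $H$ is semisimple. The element $T(\Delta^2)=(T_sT_t)^m$ acts trivially on all its simple modules, except for the two characters $T_s,T_t\mapsto v_\pm$ (see \cite[8.3.1]{GP}). Hence $T(g)-T(g')$ is a combination of the two corresponding idempotents:
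$$
T(g)-T(g')=c_+\sum_w v_+^{\ell(w)}T_w+c_-\sum_w v_-^{\ell(w)}T_w .
$$
This element lies in $H_u$, so its support omits an element of length $m$ and an element of length $m-1$. This forces $c_+=c_-=0$. Applying the character $T_s,T_t\mapsto v$ we get $v^{2mn}=1$.
\end{proof}

\subsection{Positivity in a fusion ring}\label{sect:fusion}

Define $[j]\in\Z[\la]$ by $[0]=0$, $[1]=1$ and $[j+1]=\la[j]-[j-1]$. For $j\geq 1$ it is monic of degree $j-1$. The ring $F=\Z[\la]/([m])$ has basis $[1],\dots,[m-1]$, and it obeys the usual fusion rule
\begin{equation}\label{eq:fusion}
[a][b]=\sum[c],\qquad c\text{ running from }|a-b|+1\text{ to }m-1-|a+b-m|\text{ in steps of }2 .
\end{equation}
The coefficient of $[c]$ in $[a][b]$ is symmetric in $a,b,c$, and $[m-1][a]=[m-a]$. We call an element of $F$ \emph{positive} if all its coefficients are $\geq 0$.

Endow $Fe_s\oplus Fe_t$ with the alternating form such that $\omega(e_s,e_t)=1$, and let
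$$
\rho(\sigma_r)z=z+\la\,\omega(e_r,z)\,e_r\qquad(r\in S).
$$
This defines a representation of $B$. Moreover $h\mapsto2\ii$, $T_r\mapsto\ii\rho(\sigma_r)$ defines a representation of the $\Z[h]$-form of $H$ over $F\otimes\Z[\ii]$. Indeed $[m]$ has the simple roots $2\cos(k\pi/m)$, $0<k<m$. At each nonzero root we get one of the usual two-dimensional representations \cite[8.3.1]{GP} at $v=\ii$, and at $\la=0$ we get scalars.

For $r\in S$, let $\bar r$ be the other generator and $f_r=\omega(e_r,e_{\bar r})e_{\bar r}$. Let $r_1=r,r_2,\dots$ be alternating, and put $w_k=\sigma_{r_1}\cdots\sigma_{r_k}$. We have $\rho(\sigma_r)(e_r,f_r)=(e_r,f_r+\la e_r)$ and $(e_{\bar r},f_{\bar r})=\pm(f_r,-e_r)$. By induction on $k\geq1$ this gives
\begin{equation}\label{eq:word}
\rho(w_k)(e_{r_k},f_{r_k})=\pm\big([k]e_r+[k-1]f_r,\ [k+1]e_r+[k]f_r\big).
\end{equation}
Define $r^*$ by $\sigma_r\Delta=\Delta\sigma_{r^*}$. Then $r_m=\bar r^{\,*}$, and the case $k=m$ shows that $\rho(\Delta)e_{r^*}=\pm[m-1]e_r$ for both $r\in S$.

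Let $\Lambda$ be the bipartite graph with vertices the cosets $go_r=gB_r$, and with one edge from $go_s$ to $go_t$ for each $g\in B$. Let $\bar\Lambda$ be its quotient by $\langle\Delta^2\rangle$. The formula $\iota(go_r)=g\Delta o_{r^*}$ defines an involutive automorphism of $\bar\Lambda$. The natural map from $\bar\Lambda$ to the Coxeter complex of $W$, which is a $2m$-gon, turns $\iota$ into the antipodal map. So the distance from $y$ to $\iota y$ is at least $m$, and is congruent to $m$ modulo $2$.

Fix $r_0\in S$. For a vertex $y=go_r$ of $\bar\Lambda$, let $D(y)$ be its distance from $o_{r_0}$, and put
$$
\varphi(y)=\omega(e_{r_0},\rho(g)e_r).
$$
This element of $F$ is well defined up to sign, and $\varphi(\iota y)=\pm[m-1]\varphi(y)$.

\begin{lemma}\label{lem:pos}
For every vertex $y$ of $\bar\Lambda$, one of $\pm\varphi(y)$ is positive, and it contains $[c]$ for every $c\in\{1,\dots,m-1\}$ such that
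\begin{equation}\label{eq:c}
c\equiv D(y)\pmod 2,\qquad c\leq D(y),\qquad m-c\leq D(\iota y).
\end{equation}
\end{lemma}
\begin{proof}
The statement holds for $y$ if and only if it holds for $\iota y$. By the Garside normal form, every element of $B$ can be written $x_1\cdots x_n\Delta^e$, where each $x_i$ is an alternating positive word of length between $1$ and $m-1$, and $x_{i+1}$ begins with the last letter of $x_i$. It is therefore enough to prove the following by induction on $i$. Put $g=x_1\cdots x_i$, and let $r$ be the last letter of $x_i$, or the first letter of $x_1$ if $i=0$. Then the lemma holds for $go_s$ and $go_t$, and up to a \emph{common} sign the two elements
$$
p=\omega(e_{r_0},\rho(g)e_r),\qquad q=\omega(e_{r_0},\rho(g)f_r)
$$
are positive.

For $i=0$ the two vertices have $D=0$ and $D=1$, with $\varphi=0$ and $\varphi=\pm1$ respectively, so this is clear. Assume it for $g$, and change the common sign so that $p$ and $q$ are positive. We have $x_{i+1}=w_k$ for some $1\leq k\leq m-1$. Consider the path
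$$
y_0=go_{\bar r},\quad y_1=go_r,\quad \dots,\quad y_j=gw_jo_{r_j},\quad\dots,\quad y_m=\iota y_0 .
$$
By \eqref{eq:word} we have $\varphi(y_j)=\pm([j]p+[j-1]q)$. The vertices of the edge $gw_k$ are $y_k$ and $y_{k+1}$, and the new pair is
$$
\pm\big([k]p+[k-1]q,\ [k+1]p+[k]q\big).
$$
This gives the assertion on signs. The lemma holds for $y_1$ and $y_m$. It remains to prove that $[c]$ occurs in $[j]p+[j-1]q$ when $2\leq j\leq m-1$ and $c$ satisfies \eqref{eq:c} for $y_j$.

Put $d_\nu=D(y_\nu)$ and $d'_\nu=D(\iota y_\nu)$ for $\nu=0,1$, and put $a=c-j$, $b=c+j-m$. The vertex $y_j$ is within distance $j-1$ of $y_1$, and within distance $m-j$ of $\iota y_0$. Hence \eqref{eq:c} implies
\begin{equation}\label{eq:known}
a+1\leq d_1,\qquad 1-b\leq d_1',\qquad -a\leq d_0,\qquad b\leq d_0'.
\end{equation}
In each of these inequalities the two sides have the same parity.

By induction, $p$ contains every basis element $[c']$ such that $m-d_1'\leq c'\leq d_1$ and $c'\equiv d_1\pmod 2$. This range of integers is not empty, because $d_1+d_1'\geq m$. If it meets the range given by \eqref{eq:fusion} for $[c][j]$, then $[c]$ occurs in $[j]p$. So $[c]$ occurs in $[j]p$ as soon as
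$$
|a|+1\leq d_1\quad\text{and}\quad|b|+1\leq d_1'.
$$
In the same way $[c]$ occurs in $[j-1]q$ as soon as
$$
|a+1|+1\leq d_0\quad\text{and}\quad|b-1|+1\leq d_0'.
$$
Suppose that both criteria fail. By \eqref{eq:known} and parity, we then have
$$
(d_1\leq-a-1\ \text{ or }\ d_1'\leq b-1)\qquad\text{and}\qquad(d_0\leq a\ \text{ or }\ d_0'\leq-b).
$$
Two of the four combinations give $d_1+d_0<0$ or $d_1'+d_0'<0$, which is absurd. Since $|a+b|=|2c-m|\leq m-2$, the other two give $d_1+d_0'\leq m-3$ or $d_1'+d_0\leq m-3$. But both sums are at least the distance from $y_1$ to $\iota y_0$, which is at least $m-1$. This contradiction completes the induction.
\end{proof}

\begin{lemma}\label{lem:m-2}
Let $m\geq4$, and let $u$ be alternating of length $m-2$. If $T(g)\in H_u$, then $g\in B_u$.
\end{lemma}
\begin{proof}
Write $u=r_0\cdots r_d$ with $d=m-3$, and let $y=go_{r_d}$. The operator $\rho(\sigma_{r_0})$ preserves the linear form $\omega(e_{r_0},\cdot)$, and $\rho(\sigma_{r_d})$ fixes $e_{r_d}$. So for $w\leq u$ the element $\omega(e_{r_0},T_we_{r_d})$ has degree at most $d-1$ in $\la$. Now $T(g)$ is a $\Z[h]$-combination of these $T_w$, and it acts as a power of $\ii$ times $\rho(g)$. Hence $[m-1]$ does not occur in $\varphi(y)$.

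We have $D(y)\equiv m-1\pmod2$, so $D(\iota y)$ is odd. Lemma \ref{lem:pos} with $c=m-1$ now shows that $D(y)\leq m-3$. Lifting a shortest path to $\Lambda$, we get $g\in\Delta^{2n}B_u$ for some $n$. We conclude by lemma \ref{lem:center}.
\end{proof}

This proves proposition \ref{prop:rank2} for $m\geq5$.

\subsection{The labels $3$ and $4$}

Let $m=3$. By symmetry we can assume $u=st$. Setting $\la=1$ we get the standard morphism $\rho:B\to\mathrm{SL}_2(\Z)$, whose kernel is generated by $\Delta^4$. For $w\leq st$ we have $\omega(e_s,T_we_t)=\ii^{\ell(w)}$, which is the value at $T_w$ of the character $T_s,T_t\mapsto\ii$. Hence $T(g)\in H_u$ implies $\omega(e_s,\rho(g)e_t)=1$. Then $\rho(g)e_t=\rho(\sigma_s^a)e_t$ for some $a$, and so $\rho(g)=\rho(\sigma_s^a\sigma_t^b)$ for some $b$. Lemma \ref{lem:center} gives $g\in B_u$.

Let now $m=4$ and $u=sts$. Put $X=T(g)$, and let $p,q$ be the exponent sums of $\sigma_s,\sigma_t$ in $g$. We compare $X$ with $X_0=T_s^pT_t^q$. These two elements have the same values under the four characters $\chi_{\pm\pm}:(T_s,T_t)\mapsto(v_\pm,v_\pm)$.

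Over $\Q(v)$, let $\eps_\pm$ be the idempotents of $H_s$ such that $T_s\eps_\pm=v_\pm\eps_\pm$. Since $X\in H_u$, we can write
$$
X=a_0(T_s)+\sum_{j\geq1}a_j(T_s)\,T_t\,b_j(T_s)
$$
for some polynomials $a_j,b_j$ over $\Z[h]$. Then $\eps_+X\eps_+$ lies in the plane spanned by $\eps_+$ and $\eps_+T_t\eps_+$, on which $\chi_{++}$ and $\chi_{+-}$ are coordinates. Thus $\eps_+X\eps_+=\eps_+X_0\eps_+$, and likewise $\eps_-X\eps_-=\eps_-X_0\eps_-$. Moreover
$$
\eps_+X\eps_-=\beta\,\eps_+T_t\eps_-,\qquad \eps_-X\eps_+=\bar\beta\,\eps_-T_t\eps_+,\qquad \beta=\sum_{j\geq1}a_j(v_+)b_j(v_-)\in\Z[v^{\pm1}],
$$
where the bar is the automorphism exchanging $v_+$ and $v_-$. For $X_0$ the corresponding coefficient is
$$
\beta_0=v_+^p\,\frac{v_+^q-v_-^q}{v_+-v_-}.
$$
In the irreducible representation of dimension two, $X$ and $X_0$ have the same determinant, and $T_t$ has nonzero off-diagonal entries in an eigenbasis of $T_s$. Therefore $\beta\bar\beta=\beta_0\bar\beta_0$.

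If $q=0$, it follows that $\beta=0$ and $X=X_0$. Assume $q\neq0$, and let $f=\beta/\beta_0$. The automorphism $v\mapsto-v$, $T_r\mapsto-T_r$ fixes $\eps_\pm$ and multiplies both $X$ and $X_0$ by $(-1)^{p+q}$. So $f$ is a rational function of $z=v_+/v_-=-v^2$, and $f(z)f(z^{-1})=1$. It thus has modulus $1$ on the unit circle, and has no pole there. Up to a unit, $\beta_0$ is a monic polynomial whose roots all lie on that circle. Hence $f\in\Z[z^{\pm1}]$, and so $f=\pm z^n$ for some $n$.

To determine the sign, observe that
$$
\sum_{j\geq1}a_j(v_+)b_j(v_+)=\frac{\chi_{++}(X)-\chi_{+-}(X)}{v_+-v_-}=\beta_0 .
$$
At $v=\ii$ we have $v_+=v_-$, so $\beta$ and $\beta_0$ take there the same value $q\,\ii^{p+q-1}\neq0$. Thus $f=z^n$, which means that $X=T_s^nX_0T_s^{-n}$.

In both cases we have $T(g)=T(g')$ for some $g'\in B_u$. Lemma \ref{lem:m-2} shows that $g^{-1}g'\in B_sB_t$, and then \eqref{eq:top} gives $g=g'$. This completes the proof of proposition \ref{prop:rank2}.

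\section{Supports}

In this section $(W,S)$ has arbitrary finite rank and satisfies $(*)$.

\subsection{The complexes}

Let $W^\mu$ be the Coxeter group on $S$ with labels $\mu(m_{st})$. A subset of $S$ is \emph{spherical} for a Coxeter group if it generates a finite subgroup.

\begin{lemma}\label{lem:blocks}
The groups $W$ and $W^\mu$ have the same spherical subsets. These are the disjoint unions of \emph{blocks}, where a block is a singleton or a pair with $3\leq m_{st}<\infty$, and $m_{st}=2$ whenever $s,t$ lie in different blocks.
\end{lemma}
\begin{proof}
Such a union is spherical for both groups. Any other subset contains a pair with label $\infty$, or a triangle with $b\geq3$. For such a triangle, $(*)$ gives
$$
\frac1a+\frac1b+\frac1c\ \leq\ \frac1{\mu(a)}+\frac1{\mu(b)}+\frac1{\mu(c)}\ \leq\ 1,
$$
so that it is spherical for neither group.
\end{proof}

Let $K$ be the geometric realization of the poset of spherical subsets, and let $o$ be the vertex $\emptyset$. The \emph{mirror} $K_s$ is the full subcomplex on the subsets containing $s$. For $x\in K$ we put $I(x)=\{s\mid x\in K_s\}$. For $G=B$, $W$ or $W^\mu$, let $X_G$ be the quotient of $G\times K$ which identifies $(g,x)$ with $(g',x)$ when $g^{-1}g'\in G_{I(x)}$. Thus $X_W$ and $X_{W^\mu}$ are Davis complexes, and they are simply connected \cite{DAVIS}. The space $X_B$ is the modified Deligne complex of \cite{CD}. We recall that $B_I$ is the Artin group of $W_I$ \cite{LEK}.

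By Moussong's theorem \cite[Chapter 12]{DAVIS}, $K$ has a piecewise Euclidean metric for which $X_{W^\mu}$ is a CAT(0) complex of Euclidean Coxeter cells. We use \emph{this} metric on $K$ to metrize $X_W$ and $X_B$. These are connected complexes with finitely many shapes. By \cite[Chapter I.7]{BH}, they are complete geodesic spaces, each geodesic segment is a finite concatenation of straight segments in simplices, and small balls are isometric to balls in the tangent cones.

Let $x\in K$ and $I=I(x)$. In $X_{W^\mu}$ the point $x$ is interior to the Coxeter cell of some spherical subset $J\supset I$. The tangent cone at $x$ is the product of the reflection representation of $W^\mu_J$ with the cone on the link of this cell, and $W^\mu_J$ acts trivially on the second factor. So this tangent cone is the product of the reflection representation of $W^\mu_I$ with a CAT(0) cone $C_x$ on which $W^\mu_I$ acts trivially. It follows that the tangent cone of $K$ at $x$ is
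$$
C_x\times\prod_{b}Q_b ,
$$
where $b$ runs through the blocks of $I$. Here $Q_b$ is a half-line if $b$ is a singleton, and a plane sector of angle $\pi/\mu(m_{st})$ if $b=\{s,t\}$.

For $G=B$ or $W$ we have $G_I=\prod_bG_b$. The tangent cone of $X_G$ at $x$ is therefore
\begin{equation}\label{eq:cone}
C_x\times\prod_bE_b(G),
\end{equation}
where $E_b(G)$ is obtained by gluing copies of $Q_b$, indexed by $G_b$, along their mirrors. For $G=W$, each $E_b(W)$ is a line, or the cone on a circle of length $2\pi m_{st}/\mu(m_{st})\geq2\pi$. Hence $X_W$ is locally CAT(0), and so it is CAT(0) by the Cartan--Hadamard theorem. In particular geodesics in $X_W$ are unique, and local geodesics are geodesics \cite[Chapters II.1 and II.4]{BH}. We shall not need any curvature property of $X_B$.

\subsection{Continuation of geodesics}

We call two vectors of a tangent cone \emph{opposite} if they have the same norm, and either vanish or make the angle $\pi$. Geodesics in a product are products of constant speed geodesics. So two vectors in \eqref{eq:cone} are opposite if and only if their components are opposite in each factor.

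\begin{lemma}\label{lem:local}
Let $x\in K$ and $I=I(x)$. Let $\alpha,\beta$ be unit tangent vectors to $K$ at $x$, and let $I_\alpha$ be the set of $s\in I$ such that $\alpha$ is tangent to $K_s$. Let $g\in B_I$ be such that $\alpha$ and $g\beta$ are opposite in $X_B$. Then, for all $w_1\in W$ and all nonzero $\eta\in H_{I_\alpha}$, the support of $T_{w_1}\eta\,T(g)$ contains an element $w_1w$, where $w\in W_I$ and $\alpha$, $w\beta$ are opposite in $X_W$.
\end{lemma}
\begin{proof}
For each block $b$ of $I$, denote by $\alpha_b,\beta_b,g_b$ the components of $\alpha,\beta,g$. The vectors $\alpha_b$ and $\beta_b$ have the same norm. Let $\Sigma_b$ be the set of $w\in W_b$ such that $\alpha_b$ and $w\beta_b$ are \emph{not} opposite, and let $M_b\subset H_b$ be the span of the $T_w$ for $w\in\Sigma_b$. We claim that $\Sigma_b$ is a lower ideal for the Bruhat order, and that $T(g_b)\notin M_b$.

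If $\alpha_b=0$, then $\Sigma_b$ is empty and this is clear. If $\alpha_b\neq0$ and $b$ is a singleton, then $\Sigma_b=\{1\}$ and $g_b\neq1$, so the claim follows from \eqref{eq:top}.

Assume that $\alpha_b\neq0$ and $b=\{s,t\}$. Put $m=m_{st}$, $\mu=\mu(m)<m$ and $\theta=\pi/\mu$. Let $\theta_r$ and $\theta_r'$ be the angles that $\alpha_b$ and $\beta_b$ make with the mirror of $r$ in $Q_b$, so that $\theta_s+\theta_t=\theta_s'+\theta_t'=\theta$. For an alternating word put
$$
L(r_1\cdots r_k)=\theta_{r_1}+(k-1)\theta+\theta'_{r_k}\quad(k\geq1),\qquad L(\emptyset)=|\theta_s-\theta_s'| .
$$
This is the angular length of the path from $\alpha_b$ to $r_1\cdots r_k\beta_b$ which crosses mirrors of types $r_1,\dots,r_k$. So $\Sigma_b$ consists of the elements represented by alternating words with $L<\pi$. Such words have length at most $\mu$, and hence are the unique reduced expressions of these elements. Deleting the first or the last letter does not increase $L$, so $\Sigma_b$ is a lower ideal. The values of $L$ on the two words of length $\mu$ add up to $2\pi$. Therefore $M_b\subset H_u$ for some alternating word $u$ of length $\mu$.

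Suppose that $T(g_b)\in M_b$. By proposition \ref{prop:rank2} we can write $g_b=\sigma_{r_1}^{n_1}\cdots\sigma_{r_k}^{n_k}$, where the word $r_1\cdots r_k$ is alternating, $k\leq\mu$, and all $n_j\neq0$. By \eqref{eq:top} we have $r_1\cdots r_k\in\Sigma_b$, that is, $L(r_1\cdots r_k)<\pi$. In $E_b(B)$, the sectors indexed by the partial products $\sigma_{r_1}^{n_1}\cdots\sigma_{r_j}^{n_j}$ contain a path of this same angular length from $\alpha_b$ to $g_b\beta_b$. This is impossible since these two vectors are opposite, and the claim is proved.

Next we show that the map
$$
H_{b\cap I_\alpha}\longrightarrow H_b/M_b,\qquad \eta'\mapsto\eta'\,T(g_b)
$$
is injective. If $\alpha_b=0$, then $M_b=0$ and $T(g_b)$ is invertible. Otherwise $b\cap I_\alpha$ has at most one element, so $H_{b\cap I_\alpha}$ is a field. Since $W_{b\cap I_\alpha}$ fixes $\alpha_b$, the space $M_b$ is a left module over this field. Injectivity then follows from $T(g_b)\notin M_b$.

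The tensor product of these maps over $\kk$ is injective as well. So the support of $\eta\,T(g)$ meets the set $U=\prod_b(W_b\setminus\Sigma_b)$. Let $w$ be an element of maximal length in the intersection. The vectors $\alpha$ and $w\beta$ are opposite in each $E_b(W)$ by the definition of $U$, and in $C_x$ by the hypothesis on $g$.

Since $U$ is an upper ideal of $W_I$, the element $w$ is Bruhat-maximal in the support of $\eta\,T(g)$. Finally, from $T_yT_s\in T_{ys}+\kk T_y$ we get
$$
T_{w_1}T_{w'}\in T_{w_1w'}+\sum_{w''<w'}\kk\,T_{w_1w''}\qquad(w'\in W).
$$
Hence the coefficient of $T_{w_1w}$ in $T_{w_1}\eta\,T(g)$ is equal to that of $T_w$ in $\eta\,T(g)$, which is not zero.
\end{proof}

\subsection{Proof of the embedding theorem}

The stabilizer of $o$ in $B$ is trivial. So theorem \ref{theo:inj} is a consequence of the following more precise statement.

\begin{theorem}\label{theo:support}
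For every $g\in B$, the maximum of $d_{X_W}(o,wo)$ over all $w$ in the support of $T(g)$ is equal to $d_{X_B}(o,go)$.
\end{theorem}
\begin{proof}
Assume $g\neq1$, and cut a geodesic from $o$ to $go$ into straight segments. We get points $x_0=o,x_1,\dots,x_n=o$ of $K$, any two consecutive ones being distinct and in a common simplex, and elements $g_i\in B_{I(x_i)}$, such that the $i$-th segment is $g_1\cdots g_{i-1}[x_{i-1},x_i]$ and $g=g_1\cdots g_{n-1}$. Let $\ell_i$ be the total length of the first $i$ segments, and put $\xi_i=T(g_1\cdots g_{i-1})$. Writing $d$ for the distance in $X_W$, we prove the following by induction on $i\geq 1$.
\begin{enumerate}
\item Every $w$ in the support of $\xi_i$ satisfies $d(o,wx_{i-1})\leq\ell_{i-1}$, and hence $d(o,wx_i)\leq\ell_i$.
\item Some $w$ in the support of $\xi_i$ satisfies $d(o,wx_i)=\ell_i$.
\end{enumerate}
For $i=n$ this is the theorem. For $i=1$ it is clear. Assume it for some $i<n$, and let $I=I(x_i)$. Right multiplication by $T(g_i)$ preserves the span of each coset $wW_I$, and $W_I$ fixes $x_i$. This proves (1) for $i+1$.

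Choose $w_0$ as in (2), and put $y=w_0x_i$. Let $\xi$ be the part of $\xi_i$ supported on $w_0W_I$. For $w$ in the support of $\xi$ we have
$$
d(o,wx_{i-1})\leq\ell_{i-1},\qquad d(wx_{i-1},y)=\ell_i-\ell_{i-1},\qquad d(o,y)=\ell_i .
$$
So $wx_{i-1}$ is the point at distance $\ell_{i-1}$ from $o$ on the unique geodesic $[o,y]$, and it does not depend on $w$. The support of $\xi$ is therefore contained in a single coset of
$$
W_I\cap W_{I(x_{i-1})}=W_{I_\alpha},
$$
where $\alpha$ is the unit vector at $x_i$ pointing to $x_{i-1}$. Let $w_1$ be the shortest element of this coset. Then $\xi=T_{w_1}\eta$ for some nonzero $\eta\in H_{I_\alpha}$, and $[o,y]$ ends with the segment $w_1[x_{i-1},x_i]$.

Let $\beta$ be the unit vector at $x_i$ pointing to $x_{i+1}$. Since we started from a geodesic, $\alpha$ and $g_i\beta$ are opposite in $X_B$. Lemma \ref{lem:local} provides $w\in W_I$ such that $\alpha$ and $w\beta$ are opposite, and such that $w_1w$ is in the support of $\xi\,T(g_i)$. Then $w_1w$ is also in the support of $\xi_{i+1}$. The path $[o,y]$ followed by $w_1w[x_i,x_{i+1}]$ is a local geodesic of $X_W$, hence a geodesic. Thus $d(o,w_1wx_{i+1})=\ell_{i+1}$, which proves (2) for $i+1$.
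\end{proof}

\section{Finite quotients}

\subsection{Finite modules over Hecke algebras}

We go back to the algebra $H$ over $\Z[h]$. In this subsection $W$ is any good Coxeter group of finite rank. Fix a prime $p$ and put $A=H/pH$, so that $A/hA=\F_pW$.

Let $E$ be the space of $\F_p$-linear forms on $A$ which vanish on $h^nA$ for some $n$. It is a left $A$-module through $(af)(x)=f(xa)$. Multiplication by $h$ is surjective on $E$, because $A$ is free over $\F_p[h]$. Its kernel $E_0$ is the space of all functions $W\to\F_p$, which is an injective $\F_pW$-module. Let $C\subset E_0$ consist of the functions which factor through a finite quotient of $W$. It is the union of the finite submodules of $E_0$. We put $Q=E_0/C$.

\begin{lemma}\label{lem:ext}
If $M$ is a finite $A$-module on which $h$ is nilpotent, then $\Ext^1_A(M,Q)=0$.
\end{lemma}
\begin{proof}
By d\'evissage we can assume that $hM=0$. The group $W$ is of type $FP_\infty$, as it acts properly and cocompactly on its contractible Davis complex. So its cohomology commutes with directed unions of modules. By goodness,
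$$
\Ext^i_{\F_pW}(M,C)=H^i(W,M^*\otimes C)
$$
is then equal to the continuous cohomology of the profinite completion $\widehat W$ with coefficients in $M^*\otimes C$. This $\widehat W$-module is coinduced from the trivial subgroup. Hence $\Ext^i_{\F_pW}(M,C)=0$ for all $i>0$.

Every morphism $M\to E_0$ has its image in $C$, and $E_0$ is injective. The long exact sequence attached to $0\to C\to E_0\to Q\to0$ thus gives
$$
\Hom_{\F_pW}(M,Q)=0,\qquad \Ext^1_{\F_pW}(M,Q)=0 .
$$
Now let $0\to Q\to Y\to M\to0$ be an extension of $A$-modules. Multiplication by $h$ on $Y$ induces a morphism $M\to Q$, which must be zero. So $Y$ is an $\F_pW$-module, and the extension splits.
\end{proof}

\begin{lemma}\label{lem:div}
Every finite submodule $M$ of $E$ is of the form $hM'$ for some finite submodule $M'$ of $E$.
\end{lemma}
\begin{proof}
Let $\widetilde M=\{f\in E\mid hf\in M\}$. Then $\widetilde M/C$ is an extension of $M$ by $Q$, and it splits by lemma \ref{lem:ext}. So there is a submodule $N$ of $\widetilde M$ such that $h:N\to M$ is surjective with kernel $C$. Choose a finite-dimensional subspace $L\subset N$ which maps onto $M$. For each of the finitely many generators $a\in\{h\}\cup\{T_s\mid s\in S\}$ of $A$ we have $aL\subset L+C$. Hence there is a finite submodule $C_0$ of $C$ such that $aL\subset L+C_0$ for all of them. We can take $M'=L+C_0$.
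\end{proof}

\begin{proof}[Proof of theorem \ref{theo:ring}]
Let $\xi\in H$ be nonzero, and choose $p$ such that $\xi\notin pH$. In $A$ we write $\xi=h^n\xi'$, where $\xi'$ has nonzero image in $\F_pW$. The group $W$ is finitely generated and linear, hence residually finite. So there exists $f\in C$ with $f(\xi')\neq0$. Applying lemma \ref{lem:div} $n$ times, we find $f'$ in a finite submodule of $E$ such that $h^nf'=f$. Then $(\xi f')(1)=f(\xi')\neq0$.
\end{proof}

\subsection{Application to Artin groups}\label{sect:groups}

Assume $(*)$. Then $W$ has no irreducible affine parabolic subgroup of rank at least $3$. Indeed, the triangles $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$ are excluded by $(*)$. In higher rank such a subgroup would contain an irreducible spherical subset of rank $3$, contrary to lemma \ref{lem:blocks}.

By Caprace and M\"uhlherr \cite{CM}, a Coxeter group without such subgroups acts cocompactly on its Niblo--Reeves cube complex. By Haglund and Wise \cite{HW} it is then virtually compact special, and virtually compact special groups are good by Schreve \cite{SCH}. So theorem \ref{theo:ring} applies to $W$.

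\begin{proof}[Proof of theorem \ref{theo:main}]
Let $g\neq1$. By theorem \ref{theo:inj} we have $T(g)-1\neq0$. By theorem \ref{theo:ring}, $g$ acts nontrivially on some finite $H$-module. So $B$ is residually finite.

For $n\geq1$ let $P_n=\{g\in B\mid T(g)\in1+h^nH\}$. These are normal subgroups of $B$, with $P_1=P$ and $[P,P_n]\subset P_{n+1}$. The map sending $g$ to $h^{-n}(T(g)-1)$ modulo $h$ embeds $P_n/P_{n+1}$ in the additive group $\Z W$. So each $P/P_n$ is torsion-free nilpotent. Finally $\bigcap_nP_n=1$ by theorem \ref{theo:inj}.
\end{proof}

Under $(*)$ it follows that $B$ is Hopfian, being finitely generated and residually finite. It also follows that $P$ is bi-orderable, as is every residually torsion-free nilpotent group.

\section{Main examples}

\subsection{Extra-large and triangle-free types}

In extra-large type every triangle has $a\geq4$, and without triangles the condition $(*)$ is empty. This proves cases (1) and (3) of corollary \ref{cor:main}. Case (1) contains all complete graphs with labels at least $4$, in every rank.

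\subsection{Higher dimensions}

If no label is $3$, $4$ or $5$, then every triangle has $b=2$ or $b\geq6$. This proves case (2). There is no restriction here on the position of the commuting pairs. So the spherical subsets can be arbitrarily large, and $B$ need not be two-dimensional or of FC type.

\subsection{Extensions of the Hecke algebra}

The algebra $\mathcal{C}_W$ of \cite{YH1} is generated by elements $g_s$, which satisfy the braid relations, and by commuting idempotents $e_r$ indexed by the reflections. With a single parameter $u=v^2$, its quadratic relations are
$$
g_s^2=1+(u-1)e_s(1+g_s).
$$
The augmentation $e_r\mapsto1$, $g_s\mapsto vT_s$ maps it to $H\otimes_{\Z[h]}\Z[v^{\pm1}]$. The composite with $\sigma_s\mapsto g_s$ sends $g\in B$ to a power of $v$ times $T(g)$. Theorem \ref{theo:inj} therefore implies the following.

\begin{corollary}
Under $(*)$, the group $B$ embeds in the group of units of $\mathcal{C}_W$, and of every quotient of $\mathcal{C}_W$ through which the augmentation factors.
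\end{corollary}

\subsection{The remaining triangles}

Condition $(*)$ excludes the triangles $(2,3,c)$ and $(3,3,c)$, together with the fourteen triangles such that $a\leq3$, $b\in\{4,5\}$ and $c\leq7$. Theorems \ref{theo:inj} and \ref{theo:main} say nothing about these. In particular they do not apply to the classical braid groups on at least four strands.

The restriction comes from the values of $\mu$ in proposition \ref{prop:rank2}. That proposition cannot hold with $\mu(3)=3$, because for $m=3$ the product $H_sH_tH_s$ is the whole algebra, while $B_sB_tB_s\neq B$. On the other hand, by theorem \ref{theo:ring} and \cite{HMV}, \emph{every} Artin group which embeds in its Hecke algebra is residually finite.

\end{document}
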